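\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\parskip=\medskipamount
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\def\ve{\varepsilon}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cB{\mathcal B}
\def\cQ{\mathcal Q}
\allowdisplaybreaks

\begin{document}

\title{Optimal ranges for the pair correlation of generic diagonal forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The values of almost every positive diagonal form of degree $k$ in $d$ variables have Poissonian pair correlation if and only if $k<2d$. For $d\geq3$ we find the optimal length of the intervals in which the asymptotic formula holds, both at a prescribed position and uniformly in the position.
\end{abstract}
\maketitle

\section{Introduction and statements}

Sarnak \cite{S} proved that almost all positive binary quadratic forms have Poissonian pair correlation, and VanderKam \cite{V} treated forms of higher degree. Both average over all coefficients, whereas a diagonal form of degree $k$ in $d$ variables has only $d$ of them. Bourgain \cite{B1} handled two diagonal cases by means of Dirichlet sums. Counting values up to $T$, he obtained the expected formula for all intervals of length at least $T^{-\rho}$ in a bounded range, with any $\rho<1$ when $(k,d)=(2,3)$, and with some small $\rho>0$ when $k=d$. Blomer and Li \cite{BL} proved Poisson behavior at the scale of the mean spacing when $d\geq k+2$, and when $k=2$, $d\geq3$. Ergodic methods give deterministic results for quadratic forms, in two variables \cite{EMM} and, for diagonal forms, in three \cite{KMW}.

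In this note we decide the almost sure problem for every $k$ and $d$, and for $d\geq3$ we determine the best exponents. Let $k,d\geq2$ be integers. Write $\Z_+$ and $\R_+$ for the positive integers and reals. For $\alpha\in\R_+^d$ put
$$
F(x)=\alpha_1x_1^k+\cdots+\alpha_dx_d^k,\qquad c=|\{x\in\R_+^d;\ F(x)\leq1\}|,
$$
and for an interval $I$ let
$$
R(I;T)=\#\{(m,n)\in\Z_+^d\times\Z_+^d;\ m\neq n,\ F(m),F(n)\leq T,\ F(m)-F(n)\in I\}.
$$
When $k<2d$, the formula to be expected is
\begin{equation}\label{main}
R(I;T)=\frac{c^2d^2}{k(2d-k)}\,T^{\frac{2d}k-1}\,|I|\,\big(1+O(T^{-\tau})\big).
\end{equation}
The first result concerns intervals near a prescribed point.

\begin{theorem}
Let $d\geq3$, $2\leq k<2d$, and
$$
\gamma=1-\frac{2d}k\quad\text{if }k\leq d,\qquad\quad\gamma=\frac{k-d-1}{k-2}\quad\text{if }k>d.
$$
For each $\ve>0$ there is $\tau>0$ with the following property. Fix $\xi\in\R$. For almost all $\alpha$ and every $A\geq1$, formula \eqref{main} holds uniformly for the intervals satisfying
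$$
T^{\gamma+\ve}\leq|I|\leq T^{1-\ve},\qquad I\subset\big[\xi-A|I|,\ \xi+A|I|\big].
$$
The exponent $\gamma$ is optimal: if $\gamma'<\gamma$, there is no $\alpha$ for which $R(I;T)$ is asymptotic to the main term uniformly for $I=(0,b]$, $T^{\gamma'}\leq b\leq T^{1/2}$.
\end{theorem}

Thus lengths $T^{-\rho}$ are admissible for all $\rho<2$ for ternary quadratic forms, and for all $\rho<1$ when $k=d$. Up to a factor $T^\ve$, these are the lengths at which the expected number of pairs drops to one. For $d=2$ and $k=2,3$ we prove the positive part of Theorem 1 with $\gamma=1-\frac{25}{12k}$, which we do not claim to be optimal.

The second result is uniform in the position, as are the theorems of \cite{B1}.

\begin{theorem}
Let $d\geq3$, $2\leq k\leq d$ and $\rho<\rho_0=\frac{d+1-k}k$. There is $\tau>0$ such that, for almost all $\alpha$ and every $A\geq1$, formula \eqref{main} holds uniformly for all intervals $I\subset[-A,A]$ with $|I|\geq T^{-\rho}$. For $\rho=\rho_0$ and $A>2^k\alpha_1$, the uniform asymptotic fails for every $\alpha$.
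\end{theorem}

For $(k,d)=(2,3)$ this is \cite[Theorem 1]{B1} with a rate, and it shows that the range $\rho<1$ cannot be enlarged if all positions are required. For $k=d$ it replaces the unspecified exponent of \cite[Theorem 2]{B1} by the sharp range $\rho<1/k$.

The last result is at the scale of the mean spacing. For $0\leq\eta<1$ let
$$
\Gamma_\eta=\{x\in\R_+^d;\ \min_i x_i\geq\eta\max_i x_i\},\qquad V(\lambda)=|\{x\in\Gamma_\eta;\ F(x)\leq\lambda\}|=c_\eta\lambda^{d/k}.
$$
So $\Gamma_0$ is the whole orthant. The numbers $z_m=V(F(m))$, $m\in\Gamma_\eta\cap\Z^d$, have mean spacing one. Their pair correlation is \emph{Poissonian} if, for every bounded interval $I$,
$$
\lim_{X\to\infty}\frac1X\,\#\{(m,n);\ m\neq n,\ z_m,z_n\leq X,\ z_m-z_n\in I\}=|I|.
$$

\begin{theorem}
Let $k,d\geq2$.

\noindent{\rm(i)} For $\eta=0$, the pair correlation is Poissonian for almost all $\alpha$ if $k<2d$, and for no $\alpha$ if $k\geq2d$.

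\noindent{\rm(ii)} For fixed $0<\eta<1$, it is Poissonian for almost all $\alpha$, whatever $k$ and $d$.
\end{theorem}

For instance, $x_1^3+\alpha x_2^3$ is almost surely Poissonian, while $x_1^4+\alpha x_2^4$ never is. By (ii), the failure is due to the points near the coordinate hyperplanes. Theorems 2 and 3, and Theorem 1 with $\xi=0$, are unaffected by scaling $\alpha$. They therefore hold almost surely under the normalization $\alpha_1=1$ of \cite{B1} as well.

Two questions are left open. One is to find the best exponents for $d=2$. The other is how far Theorem 2 extends once the pairs with some $m_i=n_i$ are deleted.

From \cite{B1} we take the localization of the variables and the comparison, in $L^2$ of the coefficients, of a short interval with a long one. We make this comparison one dyadic scale at a time. For $d\geq3$ this reduces the problem to counting nearly parallel vectors, and no Dirichlet sums are needed. Such counts are related to the matrix counts of \cite{S,V,BL}, and our use of the theorem of Robert and Sargos \cite{RS} follows \cite[Lemma 2]{BL}. For $d=2$ we use a Mellin transform, as in \cite{BBRR,B1,B2}.

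\section{Preliminaries}

It suffices to take $\alpha$ in a fixed compact box $K\subset\R_+^d$, and $\ve<1/100$. Let $\kappa>0$ be sufficiently small in terms of $\ve,k,d$, and put $\beta=\kappa/(16k)$. We will obtain $\tau=\beta/(3k)$. Implied constants may depend on $k,d,K,\ve,\xi,\eta,A$.

Throughout, $N$ is a large power of two and
$$
M=N^{2d-k}.
$$
We write $X\lessapprox Y$ for $X\ll N^{C\kappa}Y$ with $C=C(k,d)$. A quantity is \emph{negligible} if it is $O_B(N^{-B})$ for all $B$. A \emph{pair} is $p=(m,n)$ with $m\neq n$ in $\{1,\dots,N\}^d$. To it we attach
$$
h=h(p)=(m_i^k-n_i^k)_{1\leq i\leq d},\qquad|h|=\max_i|h_i|,
$$
so that $F(m)-F(n)=\alpha\cdot h$. For a second pair $p'$ we write $h'=h(p')$.

If $y=a^k-b^k>0$ with $a,b\in\Z_+$, then $u=a-b$ divides $y$, and $u,y$ determine $a,b$. Hence a nonzero integer $y\ll N^k$ has $\lessapprox1$ such representations. Moreover $u\leq y^{1/k}$ and $ua^{k-1}\leq y$. Summing over $u$ gives
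\begin{equation}\label{few}
\#\{(a,b)\in\Z_+^2;\ 0<a^k-b^k\leq H\}\ll H^{2/k}\log2H\qquad(H\geq1).
\end{equation}

We now localize. Let $\ell\asymp N^{1-\kappa}$ be a power of two. Divide $(0,N]$ into the intervals $(j\ell,(j+1)\ell]$, and $(0,N]^d$ into the corresponding cubes. A \emph{block} is the set of pairs with $m$ in one given cube and $n$ in another, possibly the same. There are $O(N^{2d\kappa})$ blocks. A block is \emph{regular} if, for each $i$, the indices $j,j'$ of the intervals containing $m_i,n_i$ satisfy $j,j'\geq1$ and $|j-j'|\geq2$. On a regular block, each $h_i$ has constant sign and
\begin{equation}\label{reg}
\ell^k\leq|h_i|\leq N^k.
\end{equation}
The irregular blocks contain $O(N^{2d-\kappa})$ pairs in all.

Fix a smooth even function $0\leq\chi\leq1$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Let $\phi=\widehat\chi$. Then $\int\phi=1$ and all higher moments of $\phi$ vanish. For any function $\psi$ write $\psi_\sigma(x)=\sigma^{-1}\psi(x/\sigma)$. Let $\sigma_0\asymp N^{k-\ve}$ be a power of two. A \emph{scale} is a number $\sigma=2^j$, $j\in\Z$, with $N^{-2d}\leq\sigma\leq\sigma_0$. For a set $\cQ$ of pairs define
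$$
S_\sigma(\cQ;x)=\sum_{p\in\cQ}\phi_\sigma(\alpha\cdot h-x).
$$
The theorems will follow from estimates of the form
\begin{equation}\label{star}
\sum_{\text{blocks }\cB}\big|S_\sigma(\cB;x)-S_{\sigma_0}(\cB;x)\big|\ll MN^{-\beta}.
\end{equation}

\begin{lemma}
Let $\alpha\in K$ and $T\asymp N^k$, with $\{y\in\R_+^d;\ F(y)\leq T\}\subset(0,N]^d$. Let
$$
\Omega=\{y\in\Gamma_\eta;\ T_0<F(y)\leq T\},
$$
where either $\eta=T_0=0$ and $k<2d$, or $T/2\leq T_0\leq T$. Let $I$ be an interval of length $\delta$ whose points are $O(N^{k-\ve})$, and let $\sigma\asymp\delta N^{-2\beta/3}$ be a scale. Suppose that \eqref{star}, restricted to the blocks whose two cubes meet $\Omega$, holds for all $x$ within distance $\delta$ of $I$. Then the number of pairs with $m,n\in\Omega$ and $F(m)-F(n)\in I$ is
$$
\delta\int_{T_0}^TV'(\lambda)^2\,d\lambda+O(\delta MN^{-\beta/3}).
$$
\end{lemma}

\begin{proof}
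Let $\Omega^-$ be the union of the cubes contained in $\Omega$, and $\Omega^+$ the union of those meeting it. Let $\cQ^\pm$ be the set of pairs with $m,n\in\Omega^\pm$. Choose smooth functions $0\leq f^-\leq1_I\leq f^+$, supported within distance $\delta$ of $I$, with integrals $\delta(1+O(N^{-\beta/3}))$ and $j$-th derivatives $O_j((\delta N^{-\beta/3})^{-j})$. The number we want lies between the two sums $\sum_{p\in\cQ^\pm}f^\pm(\alpha\cdot h)$.

By Taylor's formula $f^\pm*\phi_\sigma-f^\pm$ is negligible. So, up to a negligible error, these sums equal $\int f^\pm(x)S_\sigma(\cQ^\pm;x)\,dx$. Put $v=V'1_{(T_0,T]}$ and note that $\|v\|_2^2\ll M$. By \eqref{star}, it remains to show that
\begin{equation}\label{coarse}
S_{\sigma_0}(\cQ^\pm;x)=\|v\|_2^2+O(MN^{-\beta})\qquad\text{for }x\ll N^{k-\ve}.
\end{equation}

Restore the terms $m=n$, and replace each lattice point by the unit cube having it as upper corner. This costs $O(N^d\sigma_0^{-1}+N^{2d+k-1}\sigma_0^{-2})=O(MN^{-1+2\ve})$ and leaves
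\begin{equation}\label{bil}
\iint\phi_{\sigma_0}(\lambda-\lambda'-x)\,v^\pm(\lambda)\,v^\pm(\lambda')\,d\lambda\,d\lambda',
\end{equation}
where $v^\pm$ is the density of the image under $F$ of Lebesgue measure on $\Omega^\pm$.

On $\Omega^+\setminus\Omega^-$ we have $F\asymp T$. At each point $y$ of this set, either $F(y)$ is within $O(TN^{-\kappa})$ of $T$ or $T_0$, or else $\eta>0$ and $\min y_i/\max y_i=\eta+O(N^{-\kappa})$. Hence $\|v^\pm-v\|_2^2\ll MN^{-\kappa}$. By Young's inequality, replacing $v^\pm$ by $v$ in \eqref{bil} costs $O(MN^{-\kappa/2})$.

Finally, direct integration gives $\|v(\cdot+z)-v\|_2^2\ll M(|z|/T)^{1/k}$. When $T_0=0$, this uses $2d/k-1\geq1/k$. Thus \eqref{bil}, with $v$ in place of $v^\pm$, equals $\|v\|_2^2+O(MN^{-\ve/(2k)})$. This proves \eqref{coarse}.
\end{proof}

When $\eta=T_0=0$, the main term in Lemma 1 is that of \eqref{main}. We turn to averages over $\alpha$.

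\begin{lemma}
Let $\cQ$ be a set of pairs and $J$ an interval of length $L\geq\sigma$. Write $p\sim p'$ if there is a real $\lambda$ with
\begin{equation}\label{rel}
\tfrac14\leq|\lambda|\leq4,\qquad|\lambda-1|\leq4\sigma/L,\qquad|h-\lambda h'|\leq4\sigma.
\end{equation}
Then
\begin{gather}
\int_K\sup_{x\in J}\sum_{p\in\cQ}|\phi_\sigma(\alpha\cdot h-x)|\,d\alpha\ll\frac L\sigma\sum_{p\in\cQ}\frac1{\max(\sigma,|h|)},\label{first}\\
\int_K\sup_{x\in J}|S_\sigma(\cQ;x)-S_{2\sigma}(\cQ;x)|^2\,d\alpha\ll\frac L{\sigma^2}\sum_{\substack{p,p'\in\cQ\\p\sim p'}}\frac1{|h|}.\label{second}
\end{gather}
\end{lemma}

\begin{proof}
The function $y\mapsto\sup_{x\in J}|\phi_\sigma(y-x)|$ is $O(1/\sigma)$ and has integral $O(L/\sigma)$. Integrating first in a variable $\alpha_i$ with $|h_i|=|h|$ gives \eqref{first}.

For \eqref{second}, let $Z(x)=S_\sigma(\cQ;x)-S_{2\sigma}(\cQ;x)$. Since $L\geq\sigma$,
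\begin{equation}\label{sob}
\sup_J|Z|^2\ll\frac1\sigma\int_J\big(|Z|^2+|\sigma Z'|^2\big)\,dx.
\end{equation}
Both $Z$ and $\sigma Z'$ have the form
$$
\int b(u)\sum_{p\in\cQ}e\big(u(\alpha\cdot h-x)\big)\,du,\qquad e(t)=e^{2\pi it},
$$
with $b=O(1)$ supported in $\frac14\leq\sigma|u|\leq1$. Fix a Schwartz function $w\geq1_{[-1,1]}$ with $\widehat w$ supported in $[-1,1]$. Majorize $1_K(\alpha)$ by $\prod_iw(\alpha_i/C)$, with $C\geq1$ a constant, and $1_J(x)$ by $w((x-x_0)/L)$, with $x_0\in J$. Expanding the square and integrating in $\alpha$ and $x$, we bound the left side of \eqref{second} by a constant times
$$
\frac L\sigma\sum_{p,p'\in\cQ}\Big|\Big\{(u,u');\ \tfrac14\leq\sigma|u|,\sigma|u'|\leq1,\ |uh-u'h'|\leq1,\ |u-u'|\leq\tfrac1L\Big\}\Big|.
$$
If this set is nonempty, then $\lambda=u'/u$ satisfies \eqref{rel}. Its measure is $O(1/(\sigma|h|))$, because for given $u'$ the variable $u$ lies in an interval of length $2/|h|$.
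\end{proof}

We also need \cite[Theorem 2]{RS}. For $X\geq2$, $\Delta>0$ and any $\nu>0$, it gives
\begin{equation}\label{RS}
\#\{a_i\in\Z\cap(X,2X];\ |a_1^k+a_2^k-a_3^k-a_4^k|\leq\Delta\}\ll_\nu X^\nu(X^2+\Delta X^{4-k}).
\end{equation}
Let $E,E'$ be two of our intervals, both with index at least $1$, and let $|\lambda|\asymp1$. Counting integers, we claim that
\begin{equation}\label{RS2}
\#\{a,a'\in E,\ b,b'\in E';\ |a^k-b^k-\lambda(a'^k-b'^k)|\leq\Delta\}\lessapprox N^2+\Delta N^{4-k}.
\end{equation}
Indeed, put $f_E(t)=\sum_{a\in E}e(ta^k)$. Majorizing by $w(\cdot/\Delta)$ bounds the left side by
$$
O\Big(\Delta\int_{|t|\leq1/\Delta}|f_E(t)f_{E'}(t)f_E(\lambda t)f_{E'}(\lambda t)|\,dt\Big).
$$
By H\"older's inequality it suffices to bound $\Delta\int w(\Delta t/C)|f_E(t)|^4dt$, and the same integral for $E'$, where $C\geq1$ is a constant. Expanding the fourth power leads to \eqref{RS} with $\ell\leq X\leq N$, and \eqref{RS2} follows.

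\section{Proof of Theorem 1}

We allow $d=2$, with $\gamma=1-\frac{25}{12k}$. Let $J_\sigma=[\xi-N^\beta\sigma,\ \xi+N^\beta\sigma]$. We will show that, for almost all $\alpha\in K$ and all large $N$,
\begin{equation}\label{goal}
\text{\eqref{star} holds for all scales }\sigma\geq N^{k\gamma+\ve}\text{ and all }x\in J_\sigma.
\end{equation}
Given $T$, we then choose $N\asymp T^{1/k}$ as in Lemma 1, and \eqref{main} follows from that lemma.

\subsection*{Irregular blocks}
The irregular pairs with $|h|\geq N^{k-\kappa/2}$ contribute $O(MN^{-\kappa/2})$ to the sum on the right of \eqref{first}. By \eqref{few}, the number of all pairs with $|h|\leq H$ is
$$
\ll(\log N)^d\big(N^{d-1}H^{2/k}+H^{2d/k}\big)\qquad(1\leq H\leq N^k).
$$
For $1\leq H\leq N^{k-\kappa/2}$ we have $H^{2d/k-1}\leq MN^{-\kappa/(2k)}$, since $k<2d$. Also
$$
\frac{N^{d-1}H^{2/k}}{\max(\sigma,H)}\leq N^{d-1}\max(1,\sigma)^{\frac2k-1}\leq MN^{-\ve/3}.
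$$
The last inequality is clear if $k\leq d$. If $k>d$, it follows from $\sigma\geq N^{k\gamma+\ve}$ and $\gamma\geq\frac{k-d-1}{k-2}$. Summing over dyadic $H$, we obtain
\begin{equation}\label{irr}
\sum_{p\text{ irregular}}\frac1{\max(\sigma,|h|)}\ll MN^{-\kappa/(3k)}.
\end{equation}

\subsection*{Regular blocks, $d\geq3$}
For a regular block $\cB$ and a scale $\sigma<\sigma_0$ put
$$
W=\int_K\sup_{x\in J_\sigma}|S_\sigma(\cB;x)-S_{2\sigma}(\cB;x)|^2\,d\alpha.
$$
Our aim is to prove, for $\sigma\geq N^{k\gamma+\ve}$, that
\begin{equation}\label{W}
W\lessapprox M^2N^{-\ve/2}.
\end{equation}
By \eqref{second} and \eqref{reg} we have $W\lessapprox P/(\sigma N^k)$, where $P$ is the number of $(p,p')\in\cB^2$ with $p\sim p'$.

Choose the first coordinates $m_1,n_1,m_1',n_1'$, in at most $N^4$ ways, and put $\lambda_0=h_1/h_1'$. If $p\sim p'$, then $|\lambda-\lambda_0|\leq4\sigma/\ell^k=o(1)$. Hence
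\begin{equation}\label{par}
|\lambda_0|\asymp1,\qquad|h_i-\lambda_0h_i'|\lessapprox\sigma\quad(2\leq i\leq d).
\end{equation}
Applying \eqref{RS2} to each $i\geq2$ gives $P\lessapprox N^4(N^2+\sigma N^{4-k})^{d-1}$. Therefore
\begin{equation}\label{WA}
W\lessapprox M^2\Big(\frac{N^{k+2-2d}}\sigma+\Big(\frac\sigma{N^k}\Big)^{d-2}\Big).
\end{equation}
Since $d\geq3$, this proves \eqref{W} for $\sigma\geq N^{k+2-2d+\ve}$. If $k>d$, that is the whole range, because $k\gamma\geq k-d-1\geq k+2-2d$. If $k\leq d$, it includes all $\sigma\geq N^{-1/2}$.

For the smaller scales we use the integrality of $h$. We claim that
\begin{equation}\label{PB}
P\lessapprox N^{2d}\big(1+\sigma N^{k-1}+\sigma^2N^k\big)\qquad(\sigma\leq1).
\end{equation}
By the divisor bound we may count the vectors $h,h'$ instead of the pairs. Each coordinate takes at most $N^2$ values, all nonzero. For $i\geq4$, once $h_1,h_1',h_i$ are known, \eqref{par} leaves $\lessapprox1$ choices for $h_i'$. So it suffices to prove \eqref{PB} for $d=3$. In that case the vector product $h\times h'=(h-\lambda h')\times h'$ satisfies
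$$
|h\times h'|\leq Y:=8\sigma N^k.
$$

Suppose first that $h\times h'=0$. Choose $h_1,h_2',h_3$. The equation $h_2h_1'=h_1h_2'$ leaves $\lessapprox1$ choices for $h_2,h_1'$, and then $h_3'$ is determined. These solutions number $\lessapprox N^6$.

Now suppose that $h\times h'\neq0$, and fix $h$. Let $q$ be the greatest common divisor of its coordinates. The planar lattice $h^\perp\cap\Z^3$ has covolume at least $\ell^k/q$. Let $\mu(h)$ be the length of its shortest nonzero vector. The vector $(h\times h')/q$ is a nonzero point of this lattice of length $O(Y/q)$, so it has
$$
\ll\frac Y{q\mu(h)}+\frac{Y^2}{q\ell^k}
$$
possible values. Each value determines $h'$ up to a multiple of $h/q$, which leaves $\lessapprox q$ choices by \eqref{reg}. Thus there are $\lessapprox Y/\mu(h)+Y^2/N^k$ choices for $h'$.

For $1\leq U\leq N$, the number of $h$ with $\mu(h)\leq U$ is $\lessapprox N^4U^2$. To see this, take an integer vector $\nu\neq0$ with $|\nu|\leq U$ and $\nu\cdot h=0$, say with $\nu_3\neq0$. Then $\nu_1,\nu_2,h_1,h_2$ determine the nonzero integer $\nu_3h_3$, and the divisor bound applies. There are at most $N^6$ vectors $h$ in all, so a dyadic summation gives $\sum_h1/\mu(h)\lessapprox N^5$. Altogether $P\lessapprox N^6+YN^5+Y^2N^{6-k}$, which is \eqref{PB}.

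For $k\leq d$, \eqref{PB} yields
$$
W\lessapprox M^2\Big(\frac{N^{k-2d}}\sigma+\frac1N+\sigma\Big).
$$
This proves \eqref{W} in the remaining range $N^{k-2d+\ve}\leq\sigma<N^{-1/2}$.

\subsection*{Regular blocks, $d=2$}
Put $\theta=\sigma/N^k$, so that $N^{-25/12}\leq\theta\ll N^{-\ve}$. Let $\psi$ be a fixed Schwartz function with $\int\psi=0$. For $x\in J_\sigma$ let
$$
Z=\sum_{p\in\cB}\psi_\sigma(\alpha\cdot h-x).
$$
We will show that
\begin{equation}\label{two}
\int_K|Z|^2\,d\alpha\lessapprox M^2\big(\theta^{1/2}+N^{-1/12}\big).
\end{equation}
Applied to $\psi=\phi-\phi_2$ and to its derivative, this gives \eqref{W} by \eqref{sob}.

Note that $\sigma$ and $x$ are $O(\ell^kN^{-\ve/2})$. So $Z$ is negligible if $h_1,h_2$ have the same sign, and by symmetry we may assume $h_1>0>h_2$. The pairs $p_i=(m_i,n_i)$, $i=1,2$, vary independently. Fix $\alpha_1$ and put $y=\alpha_1h_1-x$, so that $\ell^k\ll y\ll N^k$. Let $\omega$ be smooth, supported in $[\frac12,2]$ and equal to $1$ near $1$. Define
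$$
G(s)=\sum_{p_1}\psi_\sigma(y-s)\,\omega(s/y),\qquad\widetilde G(t)=\int_0^\infty G(s)s^{-it}\,\frac{ds}s,\qquad D(t)=\sum_{p_2}|h_2|^{it}.
$$
Up to a negligible error, $Z=\sum_{p_2}G(\alpha_2|h_2|)$. By Plancherel's theorem for the measure $d\alpha_2/\alpha_2$, it suffices to bound $\int|\widetilde G(t)D(t)|^2dt$ by the right side of \eqref{two}.

Since $\int\psi=0$, each $p_1$ contributes $O(\sigma(1+|t|)/y^2)$ to $\widetilde G(t)$. Together with $|D|\leq N^2$, this shows that the range $|t|\leq\theta^{-1/2}$ contributes $\lessapprox N^{8-2k}\theta^{1/2}=M^2\theta^{1/2}$. Integrating by parts $j$ times, each $p_1$ also contributes $O_j(y^{-1}(y/(\sigma|t|))^j)$. As $y/\sigma\ll N^{25/12}$, the range $|t|\geq N^{5/2}$ is negligible.

In the intermediate range we bound $D$ pointwise. Write $|h_2|=a^k-b^k$, fix $a$, and consider
$$
f(b)=\log(a^k-b^k)=\sum_{\zeta^k=1}\log(a-\zeta b)=k\log a-\sum_{r\geq1}\frac1r\Big(\frac ba\Big)^{kr}.
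$$
Let $j=2$ or $3$. The first sum gives $|f^{(j)}|\ll\ell^{-j}$. In the second, all terms of $f^{(j)}$ have the same sign, and the term $r=2$ gives $|f^{(j)}|\gg\ell^{2k-j}N^{-2k}$. So $|f^{(j)}|=N^{-j+O(\kappa)}$.

Van der Corput's tests \cite[Theorems 5.9 and 5.11]{T} state that if $g$ is real and $\mu\leq|g^{(j)}|\leq Q\mu$ on an interval of length $\ell$, then over that interval
$$
\sum e(g(b))\ll\begin{cases}Q\ell\mu^{1/2}+\mu^{-1/2},&j=2,\\Q^{1/2}\ell\mu^{1/6}+\ell^{1/2}\mu^{-1/6},&j=3.\end{cases}
$$
We take $g=tf/2\pi$, with $j=2$ for $|t|\leq N^{3/2}$ and $j=3$ for $N^{3/2}<|t|\leq N^{5/2}$. This gives $|D(t)|\lessapprox N^2(|t|^{-1/2}+N^{-1/12})$. Hence
$$
|D(t)|^2\lessapprox N^4\big(\theta^{1/2}+N^{-1/6}\big)\qquad(\theta^{-1/2}\leq|t|\leq N^{5/2}).
$$
On the other hand, by Plancherel's theorem and \eqref{RS2} with $\Delta=\sigma,2\sigma,4\sigma,\dots$,
$$
\int|\widetilde G(t)|^2dt\ll\frac1{\sigma\ell^k}\sum_{p_1,p_1'}\Big(1+\frac{|h_1-h_1'|}\sigma\Big)^{-2}\lessapprox N^{4-2k}\Big(1+\frac1{\theta N^2}\Big).
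$$
Multiplying the last two bounds and using $\theta\geq N^{-25/12}$ gives \eqref{two}.

\subsection*{Conclusion}
Define
$$
\mathcal E_N(\alpha)=\sum_\sigma\ \sup_{x\in J_\sigma}\Big(\sum_{\cB\text{ regular}}|S_\sigma(\cB;x)-S_{2\sigma}(\cB;x)|+\sum_{p\text{ irregular}}|\phi_\sigma(\alpha\cdot h-x)|\Big).
$$
Here $\sigma$ runs over the scales $\sigma\geq N^{k\gamma+\ve}$, and the first inner sum is omitted for $\sigma=\sigma_0$. There are $O(\log N)$ scales and $O(N^{2d\kappa})$ blocks. By \eqref{first}, \eqref{irr}, \eqref{W} and the Cauchy--Schwarz inequality, for $\kappa$ small enough,
$$
\int_K\mathcal E_N\,d\alpha\ll MN^{\beta-\kappa/(4k)}=MN^{-3\beta}.
$$
Since $N$ runs over powers of two, the Borel--Cantelli lemma shows that almost surely $\mathcal E_N\leq MN^{-\beta}$ for all large $N$. The intervals $J_\sigma$ increase with $\sigma$, so telescoping from $\sigma$ to $\sigma_0$ gives \eqref{goal}.

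\subsection*{Optimality}
If $k\leq d$ and $b=T^{\gamma'}$, the main term of \eqref{main} tends to zero, whereas $R(I;T)$ is an integer. For $k>d$ we use the pairs with $m_i=n_i$ for all $i\geq2$. Those with $m_1=2$, $n_1=1$ show that
\begin{equation}\label{atom}
R(\{b_0\};T)\gg T^{(d-1)/k},\qquad b_0=(2^k-1)\alpha_1.
\end{equation}
If $k=d+1$, then $\gamma=0$, and \eqref{atom} says that $b\mapsto R((0,b];T)$ jumps at $b_0$ by an amount comparable to the main term. This excludes a uniform asymptotic.

If $k\geq d+2$, take $b=T^{\gamma''}$ with $\max(\gamma',0)<\gamma''<\gamma$. Allowing all $n_1<m_1\leq(b/\alpha_1)^{1/k}$ gives $R((0,b];T)\gg T^{(d-1)/k}b^{2/k}$. The ratio of this to the main term is $\gg(T^\gamma/b)^{(k-2)/k}$, which tends to infinity. Theorem 1 is proved.

\section{Proof of Theorem 2}

A first moment bound no longer disposes of the irregular pairs, as there are too many positions to consider. Instead we apply \eqref{second} to all blocks. The gain comes from the condition on $|\lambda-1|$ in \eqref{rel}, which was not used above.

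We may assume that $A$ is an integer. Choose $\ve$ with $2\ve\leq k(\rho_0-\rho)$, and put $J=[-3A,3A]$. By Lemma 1, it suffices to prove \eqref{star} almost surely, for large $N$, for all $x\in J$ and all scales $\sigma$ with $N^{k-d-1+\ve}\leq\sigma\leq1/64$. For $\sigma=1/64$ it holds by \eqref{goal} with $\xi=0$.

We claim that, with $L=6A$ and $\sigma\leq1/64$, the sum over all pairs satisfies
\begin{equation}\label{unif}
\sum_{p\sim p'}\frac1{|h|}\lessapprox N^{2d-2}\big(1+\sigma N^{4-k}\big).
\end{equation}
Here $|\lambda-1|\leq4\sigma\leq\frac1{16}$ and $|h-\lambda h'|\leq\frac1{16}$. In particular $h_i=0$ if and only if $h_i'=0$. By symmetry we may assume $|h|=h_1\in[H,2H)$, with $1\leq H\leq N^k$ a power of two. Then
\begin{equation}\label{close}
H/2\leq h_1'\leq4H,\qquad|h_1-h_1'|\ll\sigma H.
\end{equation}
Since $|h_i|\leq h_1$, we also have $h_i'=h_ih_1'/h_1+O(1)$ for all $i$.

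Given the first coordinates, there are therefore $\lessapprox N^2$ choices for $(m_i,n_i,m_i',n_i')$ for each $i\geq2$. Indeed, $N^2$ of them have $h_i=h_i'=0$. In the other case $(m_i,n_i)$ leaves $O(1)$ nonzero values of $h_i'$, each with $\lessapprox1$ representations. Let $E(H)$ be the number of $(m_1,n_1,m_1',n_1')$ with $h_1\in[H,2H)$ satisfying \eqref{close}. Then \eqref{unif} will follow from
\begin{equation}\label{EH}
E(H)/H\lessapprox1+\sigma N^{4-k}.
\end{equation}

If $k=2$, the divisor bound gives $E(H)\lessapprox H(1+\sigma H)$, which suffices. Let $k\geq3$. By \eqref{few} there are $\lessapprox H^{2/k}$ choices for $(m_1,n_1)$. Next fix $u=m_1'-n_1'\ll H^{1/k}$, and note that $m_1'\ll(H/u)^{1/(k-1)}$. The function $f(b)=(b+u)^k-b^k$ is increasing and convex for $b>0$, and
$$
f'(b)\geq ku(b+u)^{k-2}\geq f(b)/(b+u).
$$
So its values at consecutive integers, when they lie in $[H/2,4H]$, differ by $\gg H(u/H)^{1/(k-1)}$. The number of $(m_1',n_1')$ satisfying \eqref{close} is thus
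$$
\ll\sum_{u\ll H^{1/k}}\Big(1+\sigma\Big(\frac Hu\Big)^{\frac1{k-1}}\Big)\ll H^{1/k}+\sigma H^{2/k}.
$$
Hence $E(H)/H\lessapprox H^{3/k-1}+\sigma H^{4/k-1}$. This gives \eqref{EH}, the right side being $O(1)$ when $k\geq4$.

By \eqref{second} and \eqref{unif}, every block $\cB$ satisfies
$$
\int_K\sup_{x\in J}|S_\sigma(\cB;x)-S_{2\sigma}(\cB;x)|^2d\alpha\lessapprox M^2\Big(\Big(\frac{N^{k-d-1}}\sigma\Big)^2+\frac{N^{k+2-2d}}\sigma\Big).
$$
As $d\geq3$, the right side is $O(M^2N^{-\ve})$ for $\sigma\geq N^{k-d-1+\ve}$. We sum over blocks and scales and apply the Borel--Cantelli lemma as in Section 3. Telescoping from $\sigma$ to $1/64$ then gives \eqref{star}, and hence \eqref{main}.

Finally let $\rho=\rho_0$ and $A>2^k\alpha_1$. The intervals $[b_0-T^{-\rho},b_0)$ and $[b_0-T^{-\rho},b_0]$ lie in $[-A,A]$ for large $T$. They have the same main term, of order $T^{(d-1)/k}$. By \eqref{atom}, the asymptotic cannot hold for both. Theorem 2 is proved.

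\section{Proof of Theorem 3}

We first check that, for the positive assertions, the hypothesis of Lemma 1 holds almost surely for all large $N$, with $T/2\leq T_0\leq T$, whenever $I$ has length $\asymp N^{k-d}$ and its points are $O(N^{k-d})$.

If $\eta=0$ and $k<2d$, this follows from \eqref{goal} with $\xi=0$ and $\ve$ small, since $k\gamma<k-d$.

If $\eta>0$, we repeat the conclusion of Section 3 for the scales $\sigma\geq N^{k-d-1/12}$, using only blocks in which all coordinates are $\gg N$. The proofs of \eqref{WA} and \eqref{two} did not use $k<2d$, and they give \eqref{W} at these scales. Only \eqref{irr} needs a new proof. We now have $|h_i|\asymp N^{k-1}|m_i-n_i|$, so there are $O(N^d(H/N^{k-1})^d)$ pairs with $|h|\leq H$. Thus the pairs with $|h|\leq N^{k-\kappa/2}$ contribute $O(MN^{-(d-1)\kappa/2})$ to \eqref{irr}. The other irregular pairs contribute $O(MN^{-\kappa/2})$, as before.

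Now fix a bounded interval $I$ and $1<q<3/2$. Consider the pairs with $T/q<F(n)\leq T$ and $z_m-z_n\in I$. They satisfy $F(m)=F(n)+o(T)$ and, by the mean value theorem,
$$
z_m-z_n=V'(T)\big(F(m)-F(n)\big)\big(1+O(q-1)\big),\qquad1/V'(T)\asymp N^{k-d}.
$$
Apply Lemma 1 to slightly larger and slightly smaller shells and intervals. As $T\to\infty$ with $q$ fixed, the number of these pairs is
$$
\frac{|I|+O(q-1)+o(1)}{V'(T)}\int_{T/q}^TV'(\lambda)^2d\lambda=\big(|I|+O(q-1)+o(1)\big)\big(V(T)-V(T/q)\big).
$$
Sum over $T,T/q,T/q^2,\dots$, and then let $q\to1$. This shows that there are $(|I|+o(1))X$ pairs with $z_n\leq X$ and $z_m-z_n\in I$. Since $z_m=z_n+O(1)$, imposing also $z_m\leq X$ does not change the asymptotic. The positive assertions follow.

It remains to treat $\eta=0$ and $k\geq2d$, with $\alpha$ arbitrary. Fix $0<s\leq1$, let $X$ be large, and put $U=c_1X^{1/d}$. Consider $m=(a,y)$ and $n=(b,y)$ with
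$$
y\in\Z^{d-1}\cap[U/2,U]^{d-1},\qquad1\leq b<a\leq c_2(sU^{k-d})^{1/k}.
$$
Here $c_1,c_2>0$ are small constants depending only on $\alpha,k,d$. Then $F(m),F(n)\asymp U^k$, $z_m,z_n\leq X$, and $0<z_m-z_n\leq s$. The number of these pairs is
$$
\gg U^{d-1}\big(sU^{k-d}\big)^{2/k}\gg s^{2/k}X\,U^{1-2d/k}\geq s^{2/k}X,
$$
with constants independent of $s$. Since $k\geq4$, this exceeds $2sX$ if $s$ is small enough. So the pair correlation is not Poissonian, and Theorem 3 is proved.

\end{document}
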